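\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage[headings]{fullpage}

\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\newtheorem{Remark}[equation]{Remark}

\newcommand{\G}{\mathbb{G}}
\renewcommand{\SS}{\mathbb{S}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CP}{\mathbb{C}P^{\infty}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Ab}{\bar{A}}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}

\title{Splitting the orientations of higher real $K$-theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

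\begin{abstract}
Fix a prime $p$ and a height $n\geq 1$, and let $X$ be a homotopy commutative $K(n)$-local ring spectrum. We show that some positive multiple of the tautological line bundle over $\CP$ is $X$-orientable if and only if $X$ is a retract of a module over the higher real $K$-theory $EO$. We deduce a $K(n)$-local analogue, at all heights and primes, of the Anderson--Brown--Peterson splitting of $MSpin\to ko$: for such an $X$, and for any maximal finite subgroup $G$ of the Morava stabilizer group, every ring map
\[
 X\to E^{hG}
\]
has a section. In particular each of these spectra $E^{hG}$ is a summand of a $K(n)$-localized Thom spectrum. Both results come from a criterion in the style of Noether's theorem on tame ramification: if $K(n)_*X$ is even, then a unital map $E^{hG}\to X$ exists if and only if the wild inertia groups of $X$ are conjugate into $G$.
\end{abstract}

\maketitle
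\tableofcontents

\section{Introduction}

An orientation is a map out of a Thom spectrum. The theory of \cite{MQRT,ABGHR} identifies such maps with null-homotopies of a composite
\[
 B\to BGL_1S\to BGL_1X.
\]
The classical calculations of bordism groups depend on maps going the other way. At the prime $2$, the orientations of $H\F_2$, $H\Z$, and $ko$ by $MO$, $MSO$, and $MSpin$ all have sections; the last of these is due to Anderson, Brown, and Peterson \cite{ABP}. The obstruction theory of \cite{ABGHR} was prepared for the construction of the next orientation in the sequence, $MString\to tmf$ \cite{AHR}, which is conjectured to split at $2$ as well. But that theory gives no way to map \emph{into} a Thom spectrum, and so it leaves open the question of which orientations split, and why.

In this paper we answer the question one chromatic height at a time, for orientations of the higher real $K$-theories, which continue the sequence $KO$, $TMF$ to all heights and primes. The answer does not depend on the geometry of the source, on characteristic classes, or on an $E_\infty$ structure. What matters is whether the source orients some multiple of the tautological line bundle. This condition turns out to be much stronger than it looks, for there is a single spectrum $EO$ which maps unitally to every $K(n)$-local ring satisfying it.

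All of our results are $K(n)$-local. We do not prove the conjecture for connective $tmf$, and Remark \ref{rem-connective} indicates where the method stops. Nor do we describe the complementary summands, as \cite{ABP} does for $MSpin$.

\subsection{Orientations and tame ramification}

The proof follows a pattern from algebra. Let a finite group $\Pi$ act on a commutative $\F_p$-algebra $B$, and let $H$ be a subgroup. The trace
\[
 \tr\colon B^{H}\to B^{\Pi}
\]
is surjective if and only if, at each prime of $B$, a Sylow $p$-subgroup of the inertia group is conjugate into $H$. For $H=1$ this is the familiar criterion for tame ramification. An element $z$ of trace $1$ then gives a retraction $b\mapsto \tr(zb)$ of $B^H$ onto $B^\Pi$.

A Galois extension of ring spectra need not have a surjective trace, as Rognes observed in the case of $KO\to KU$ \cite[Example 6.4.4]{Rognes}. In that example the action on $\pi_0$ is wildly ramified. In general one would expect further obstructions, since $z$ has to survive a homotopy fixed point spectral sequence. They can be avoided, because in characteristic $p$
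\begin{equation}\label{eq-frob}
 \tr(z^{p})=\tr(z)^{p},
\end{equation}
and a high enough $p$-power of $z$ does survive.

We apply this to the Galois extensions of a $K(n)$-local ring $X$ which come from Lubin--Tate theory. There are three further ingredients. A Thom class over $\CP$ provides a nonconstant function on the formal group which is fixed by the wild inertia, so the inertia is finite. Next, the Galois group is profinite, so infinitely many retractions have to be made compatible. This is possible because the adjoint representation of a finite $p$-subgroup of the stabilizer group is a permutation representation. Finally, a nilpotence argument passes from Thom spectra to arbitrary rings, whose Morava $K$-theory need not be even.

\subsection{Earlier work}

For complex orientations the model is the theorem of Hovey and Sadofsky that $L_{K(n)}BP$ splits into suspensions of $L_{K(n)}E(n)$ \cite{HSa}. At height $2$, Devalapurkar has shown that $MString\to tmf$ is surjective on homotopy groups \cite{Dev}, and Laures and Schuster have studied the $K(2)$-local splitting problem \cite{LS}. The closest result we know is due to Tokic \cite{Tokic}. He shows that the $K(2)$-local string orientation at $2$ has a section after tensoring with a finite extension of the sphere, and he raises the problem of descending it. Our splitting theorem contains this descent as a special case.

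Bounds for the multiple of a vector bundle needed to orient a higher real $K$-theory have been given by Kitchloo and Wilson \cite{KW}, Bhattacharya and Chatham \cite{BC}, and Duan, Li, and Shi \cite{DLS}. Theorem \ref{t-universal} is a converse to results of this kind. For $E_\infty$ rings, the reduction from all complex bundles to $\CP$ is in \cite{BC}, where it is noted that Quillen's multiplicative argument has no evident extension to multiples of the line bundle.

The device of raising an invariant class to a power until it survives goes back to Quillen \cite{Quillen}. We use it in the form given by Mathew, Naumann, and Noel \cite{MNN}; see also the treatment of Thom classes in \cite{DLS}.

\section{Overview}

In this section we fix notation and state the main results.

\subsection{Conventions}

Let $\Gamma$ be a formal group of height $n$ over $\F_p$, and let $k$ be a finite field over which all of its geometric endomorphisms are defined. The usual choice is the Honda formal group with $k=\F_{p^n}$. When discussing $TMF$ at $2$ and $3$ we use the formal groups of $y^2+y=x^3$ over $\F_4$ and of $y^2=x^3-x$ over $\F_9$.

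Let $\mathcal O$ be the endomorphism ring of $\Gamma$ over $k$, so that $D=\mathcal O[1/p]$ is a central division algebra over $\Q_p$ of dimension $n^2$. Put
\[
 \SS=\mathcal O^{\times},\qquad \G=\SS\rtimes\Gal(k/\F_p).
\]
The group $\SS_+$ of strict automorphisms is the Sylow pro-$p$ subgroup of $\SS$, and it is normal in $\G$. Let $E$ be the Lubin--Tate spectrum, and let $\m\subset E_0$ be the maximal ideal. The maximal finite $p$-subgroups of $\SS$ are all conjugate in $\G$ (Lemma \ref{l-max}). We fix one, $P_{\max}$, and set
\[
 EO=E^{hP_{\max}}.
\]

We work with $K(n)$-local spectra, with smash product $\otimes$ and unit $\one$, and we write $E_*X=\pi_*(E\otimes X)$. Thom spectra are localized without change of notation. A \emph{ring} is a commutative monoid in the homotopy category, and a \emph{ring map} is a map of such monoids. A map of spectra between rings is \emph{unital} if it preserves the unit. A ring $X$ is \emph{even} if $K(n)_*X$ is concentrated in even degrees.

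A virtual bundle $\xi$ of rank zero over a connected space is \emph{$X$-orientable} if there is a map $M\xi\to X$ which restricts to the unit on a fiber. We write $MU[m]$ for the Thom spectrum of $m\colon BU\to BU$.

\subsection{Virtually orientable rings}

Let $L$ be the tautological line bundle over $\CP$. The \emph{degree} of a finite sum
\begin{equation}\label{eq-xi}
 \xi=\sum_{a\neq 0}c_a\,(L^{a}-1),\qquad c_a\in\Z,
\end{equation}
is the integer $\deg\xi=\sum_a c_a\,p^{\,n\,v_p(a)}$.

\begin{Definition}
A ring $X$ is \emph{virtually orientable} if some bundle \eqref{eq-xi} of nonzero degree is $X$-orientable.
\end{Definition}

For example, $m(L-1)$ has degree $m$. If $p^s\geq r$, then $v_p(p^s+j)=v_p(j)$ for $0<j<r$, and so
\begin{equation}\label{eq-cover}
 \deg\bigl((L-1)^{r-1}(L^{p^s}-1)\bigr)=\pm p^{ns}.
\end{equation}
This bundle lifts to $BU\langle 2r\rangle$. Hence the Thom spectra of all the connective covers of $BU$ and $BO$ are virtually orientable.

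\begin{Theorem}\label{t-universal}
For a $K(n)$-local ring $X$, the following are equivalent.
\begin{enumerate}
\item $X$ is virtually orientable.
\item Some positive multiple of the universal bundle over $BO$ is $X$-orientable.
\item There is a ring map $MU[m]\to X$ for some $m\geq1$.
\item There is a unital map $EO\to X$.
\item The spectrum $X$ is a retract of an $EO$-module.
\end{enumerate}
\end{Theorem}

When $X$ is an $E_\infty$ ring, condition (2) says that the obstruction $BO\to BGL_1X$ of \cite{ABGHR} has finite order in $[BO,BGL_1X]$. The theorem shows that this order is either infinite or a divisor of the order for $EO$.

\begin{Corollary}\label{c-rigid}
If $X$ is virtually orientable, then every $EO$-orientable spherical fibration is $X$-orientable. At height $2$, a ring is virtually orientable if and only if it orients all string bundles.
\end{Corollary}

\subsection{Sections of orientations}

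\begin{Theorem}\label{t-split}
Let $G$ be a maximal finite subgroup of $\G$, and let $\sigma\colon X\to E^{hG}$ be a ring map.
\begin{enumerate}
\item If $X$ is virtually orientable, then $\sigma$ has a section.
\item If $G$ contains $P_{\max}$, then $\sigma$ has a unital section if and only if $X$ is virtually orientable.
\end{enumerate}
\end{Theorem}

Orientations to which the theorem applies exist at every height.

\begin{Corollary}\label{c-summand}
For each maximal finite subgroup $G\subset\G$ there are an integer $m\geq 1$ and a ring map $MU[m]\to E^{hG}$ which exhibits $E^{hG}$ as a $K(n)$-local summand.
\end{Corollary}

At $p=2$ and $3$ the spectrum $L_{K(2)}TMF$ is $E^{hG}$ for a maximal finite subgroup $G$ containing $P_{\max}$. So in that case the theorem splits the string orientation, together with its restriction to each higher connective cover.

\subsection{Inertia}

Let $X$ be an even ring. The group $\G$ acts on the commutative rings
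\[
 A=E_0X,\qquad \Ab=A/\m A.
\]

\begin{Definition}
A \emph{point} of $X$ is a homomorphism $x$ from $\Ab$ to a field. Its \emph{inertia group} and its \emph{wild inertia group} are
\[
 I_x=\{g\in\G\mid x\circ g=x\},\qquad P_x=I_x\cap\SS_+.
\]
\end{Definition}

Since $I_x$ acts trivially on $k$, it lies in $\SS$, and so the index $[I_x:P_x]$ is finite and prime to $p$.

\begin{Theorem}\label{t-inertia}
Let $X$ be an even ring and let $G\subset\G$ be a finite subgroup. There is a unital map $E^{hG}\to X$ if and only if every wild inertia group of $X$ is conjugate in $\G$ to a subgroup of $G$.
\end{Theorem}

After some preparation in \S\ref{s-galois}, we prove Theorem \ref{t-inertia} in \S\ref{s-inertia}, Theorem \ref{t-universal} in \S\ref{s-thom}, and Theorem \ref{t-split} in \S\ref{s-split}. The group theory is collected in Appendix \ref{s-groups}.

\section{Galois extensions of the $K(n)$-local sphere}\label{s-galois}

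\subsection{Recollections}\label{s-recall}

We use the following results.

\begin{enumerate}
\item[(a)] \cite{DH} For each closed subgroup $H\subset\G$ there is an $E_\infty$ ring $E^{hH}$, which is the usual homotopy fixed point spectrum when $H$ is finite. We have $E^{h\G}\simeq\one$. If $V_0\supset V_1\supset\cdots$ are open subgroups with intersection $H$, then $E^{hH}\simeq\colim E^{hV_i}$. Moreover $E_*E^{hH}$ is the ring $C(\G/H,E_*)$ of continuous functions, with action $(gf)(z)=g(f(g^{-1}z))$.

\item[(b)] \cite[Theorem 5.4.4]{Rognes} Let $H$ be an open or finite subgroup, and let $N\subset H$ be closed, normal, and of finite index. Then $E^{hH}\to E^{hN}$ is a faithful $H/N$-Galois extension. Since $K(n)$-local Tate spectra of finite groups vanish, $E^{hH}\otimes X\simeq(E^{hN}\otimes X)^{h(H/N)}$ for all $X$.

\item[(c)] (Hopkins--Ravenel; see \cite[Proposition 10.10]{Mathew}.) Let $\iota\colon J\to\one$ be the fiber of the unit of $E$. Then $\iota^{\otimes N}$ is null for some $N$.

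\item[(d)] If $K(n)_*X$ is even, then $E_*X$ is the $\m$-adic completion of a free module on generators of degree zero \cite[Proposition 8.4]{HSt}. In this case $\G$ acts discretely on each $E_tX/\m^r$, and the $K(n)$-local $E$-based Adams spectral sequence takes the form
\[
 H^s_c(\G;E_tX)\Longrightarrow\pi_{t-s}X
\]
by \cite{BH}. It converges strongly by (c).
\end{enumerate}

Let $\Pi$ be a finite group. As in \cite{MNN}, a spectrum with $\Pi$-action is \emph{nilpotent} if it lies in the thick subcategory generated by the induced objects $\Pi_+\otimes W$. Nilpotence is preserved by restriction to subgroups and by tensoring with any $\Pi$-object. If $Y$ is nilpotent, then there is an integer $N$ such that, for every spectrum $Z$, the homotopy fixed point spectral sequence of $F(Z,Y)$ converges strongly and has
\begin{equation}\label{eq-line}
 E_N^{s,*}=0\quad\text{for } s\geq N.
\end{equation}
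This is the horizontal vanishing line of \cite[\S2]{MNN}. The bound is independent of $Z$ because $F(Z,-)$ is exact and preserves induced objects.

\begin{Lemma}\label{l-nilp}
If $U\subset\G$ is open and normal, then $E^{hU}$ is nilpotent for the action of $\G/U$. If $G\subset\G$ is finite, then $E$ is nilpotent for the action of $G$.
\end{Lemma}

\begin{proof}
By (c), $\one$ lies in the thick subcategory generated by $E$-modules, and hence in the one generated by the spectra $E^{hU}\otimes W$. Tensor with $E^{hU}$. By (b), the spectrum $E^{hU}\otimes E^{hU}\otimes W$, with the action on its first factor, is induced. This proves the first claim. For the second, choose $U$ with $U\cap G=1$. Then $G$ embeds in $\G/U$, and $E$ is an equivariant retract of $E^{hU}\otimes E$.
\end{proof}

\subsection{Powers of invariant classes}

Let $X$ be a ring. In this subsection $(Y,\Pi)$ is one of the pairs
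\begin{equation}\label{eq-pairs}
 Y=E^{hU}\otimes X,\quad \Pi\subset\G/U;\qquad\text{or}\qquad Y=E\otimes X,\quad \Pi\subset\G\text{ finite},
\end{equation}
where $U$ is open and normal. The group acts trivially on $X$, so the multiplication $Y\otimes Y\to Y$ is a map of $\Pi$-objects, although $X$ is only a ring up to homotopy.

\begin{Lemma}\label{l-power}
Let $\xi$ be a complex virtual bundle of rank zero over a space $B$. The following hold for all sufficiently large powers $q$ of $p$.
\begin{enumerate}
\item If $z\in Y^0(M\xi)$ is fixed by $\Pi$, then $z^q\in Y^0(M(q\xi))$ lifts to $(Y^{h\Pi})^0(M(q\xi))$.
\item If $\epsilon$ is in the kernel of $(Y^{h\Pi})^0(B)\to Y^0(B)$, then $(1+\epsilon)^q=1$.
\end{enumerate}
\end{Lemma}

Taking $B$ to be a point, part (1) applies to invariant elements of $\pi_0Y$.

\begin{proof}
Let $d$ be the order of a Sylow $p$-subgroup of $\Pi$. The Thom diagonals make $\bigoplus_jY^*(M(j\xi))$ a ring, which is graded commutative because $\xi$ is complex. They also pair the homotopy fixed point spectral sequences of the spectra $F(M(j\xi),Y)$. In positive filtration these spectral sequences are annihilated by $d$. So if $w$ is a class of bidegree $(0,0)$ on the $r$th page, then
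\[
 d_r(w^d)=d\,w^{d-1}d_r(w)=0.
\]
By Lemma \ref{l-nilp} and \eqref{eq-line}, the class $z^{d^N}$ is a permanent cycle. This gives (1).

In (2) the class $\epsilon$ has positive filtration, so \eqref{eq-line} gives $\epsilon^N=0$ and $d^N\epsilon=0$. For large $q$, the integer $d^N$ divides $\binom{q}{i}$ whenever $0<i<N$.
\end{proof}

\section{Inertia and unital maps}\label{s-inertia}

Throughout this section $X$ is an even ring.

\subsection{The trace}

Let $V'\subset V$ be open subgroups of $\G$. We say that the pair $(V,V')$ is \emph{tame} for $X$ if, for every point $x$, the group $I_x\cap V$ has an orbit on $V/V'$ of cardinality prime to $p$. The next lemma is classical for finite groups.

\begin{Lemma}\label{l-trace}
If $(V,V')$ is tame, then there is an element $\bar z\in\Ab^{V'}$ with $\sum_{g\in V/V'}g\bar z=1$.
\end{Lemma}

\begin{proof}
First let $x_1,x_2\colon\Ab\to\Omega$ be homomorphisms to a field which agree on $\Ab^{V'}$. We claim that $x_2=x_1h$ for some $h\in V'$. Given $b_1,\dots,b_r\in\Ab$, put $\ell=T-\sum b_iT_i\in\Ab[T,T_1,\dots,T_r]$. The $V'$-orbit of $\ell$ is finite, and its product has invariant coefficients. By unique factorization over $\Omega$, we have $x_2(\ell)=x_1(h\ell)$ for some $h\in V'$. The set of such $h$ is closed, so the claim follows from the compactness of $V'$.

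The image of the trace $\Ab^{V'}\to\Ab^V$ is an ideal. Suppose it is proper. Since $\Ab$ is integral over $\Ab^V$, there is a point $x\colon\Ab\to\Omega$ which vanishes on it. Put $I=I_x\cap V$. For all $z\in\Ab^{V'}$ we have
\[
 0=\sum_{g\in V/V'}x(gz)=\sum_{g\in I\backslash V/V'}|IgV'/V'|\cdot x(gz).
\]
By the claim, distinct double cosets give distinct homomorphisms $xg\colon\Ab^{V'}\to\Omega$. These are linearly independent, by Dedekind's lemma. Hence every orbit of $I$ on $V/V'$ has cardinality divisible by $p$, contrary to hypothesis.
\end{proof}

\begin{Lemma}\label{l-free}
Let $U\subset\G$ be an open normal subgroup which meets every inertia group trivially. Then $\pi_0(E^{hU}\otimes X)\to A$ is an isomorphism onto $A^U$, and $A^U\to\Ab^U$ is surjective.
\end{Lemma}

\begin{proof}
Let $N$ be an $\Ab$-module with a compatible discrete action of $U$, and let $W\subset U$ be open and normal. The pair $(U,W)$ is tame, so $\Ab^W$ contains an element of trace $1$. Multiplication by this element exhibits the identity of $N^W$ as a trace, and so $H^s(U/W;N^W)=0$ for $s>0$. Passing to the colimit over $W$ gives $H^s_c(U;N)=0$ for $s>0$.

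Apply this to the modules $\m^rE_tX/\m^{r+1}E_tX$. We find that $H^s_c(U;E_tX/\m^r)=0$ for $s>0$, and that the maps
\[
 (E_tX/\m^{r+1})^U\to(E_tX/\m^r)^U
\]
are surjective. In the limit, $A^U\to\Ab^U$ is surjective and $H^s_c(U;E_tX)=0$ for $s>0$. Now $E_*(E^{hU}\otimes X)=C(\G/U,E_*X)$. By Shapiro's lemma, the spectral sequence (d) for $E^{hU}\otimes X$ has $E_2$-term $H^*_c(U;E_*X)$, so it is concentrated on the zero line.
\end{proof}

\begin{Proposition}\label{p-noether}
Suppose that the inertia groups of $X$ are finite and that $(V,V')$ is tame. Then the map of spectra
\[
 E^{hV}\otimes X\to E^{hV'}\otimes X
\]
has a left inverse.
\end{Proposition}

\begin{proof}
Choose a torsion-free open normal subgroup $U\subset\G$ contained in $V'$. It meets the inertia groups trivially, so Lemma \ref{l-free} applies to $Y=E^{hU}\otimes X$. Take $\bar z$ as in Lemma \ref{l-trace}, and lift it to $b\in A^U=\pi_0Y$. Let $H=V'/U$, and let $H_p$ be a Sylow $p$-subgroup. The element
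\[
 z=\frac{1}{[H:H_p]}\sum_{g\in H/H_p}g\Bigl(\prod_{h\in H_p}hb\Bigr)
\]
is fixed by $H$ and reduces to $\bar z^{|H_p|}$. By Lemma \ref{l-power}, there is a class $\tilde z\in\pi_0(E^{hV'}\otimes X)$ whose image in $\Ab$ is $\bar z^q$, for some power $q$ of $p$.

The transfer $E^{hV'}\to E^{hV}$ for the subgroup $H\subset V/U$ is a map of $E^{hV}$-modules. Therefore the composite
\[
 E^{hV}\otimes X\to E^{hV'}\otimes X\xrightarrow{\ \tilde z\ }E^{hV'}\otimes X\xrightarrow{\ \tr\otimes X\ }E^{hV}\otimes X
\]
is multiplication by $t=(\tr\otimes X)(\tilde z)$. By the double coset formula, the image of $t$ in $\Ab$ is
\[
 \sum_{g\in V/V'}g\bar z^{\,q}=\Bigl(\sum_{g\in V/V'}g\bar z\Bigr)^q=1.
\]
As $A$ is $\m$-adically complete, the image of $t$ is a unit in $A$, and hence in $A^U=\pi_0Y$. Thus multiplication by $t$ is a map of $E^{hV}$-modules which becomes an equivalence after the faithful base change $E^{hV}\to E^{hU}$. So it is an equivalence.
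\end{proof}

\subsection{Unital maps: proof of Theorem \ref{t-inertia}}

Suppose first that every $P_x$ is conjugate into $G$. Then the inertia groups are finite. Since $\SS_+$ is normal, every $P_x$ is conjugate into $P=G\cap\SS_+$. There is a ring map $E^{hG}\to E^{hP}$, so it suffices to treat $P$.

By Proposition \ref{p-tower}, there are open subgroups $V_0\supset V_1\supset\cdots$ with intersection $P$, such that each finite subgroup of $V_i$ is conjugate into $P$ by an element of $V_i$. In particular $I_x\cap V_i$ fixes a point of $V_i/V_{i+1}$, so the pairs $(V_i,V_{i+1})$ are tame. The pair $(\G,V_0)$ is tame too: $P_x$ fixes a point of $\G/V_0$, and the $I_x$-orbit of that point has cardinality dividing $[I_x:P_x]$.

By Proposition \ref{p-noether}, each map in the sequence
\[
 X\to E^{hV_0}\otimes X\to E^{hV_1}\otimes X\to\cdots
\]
has a left inverse. Composing these, we obtain maps $E^{hV_i}\otimes X\to X$ which extend the identity of $X$ and are compatible up to homotopy. They extend over the colimit, which is $E^{hP}\otimes X$ by (a). The composite $E^{hP}\to E^{hP}\otimes X\to X$ is unital.

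Conversely, a unital map $E^{hG}\to X$ induces an equivariant additive map $C(\G/G,k)\to\Ab$ which preserves $1$. Composing with a point $x$ gives a $P_x$-invariant additive function $\mu$, with values in a field of characteristic $p$ and with $\mu(1)=1$. Let $W\subset\G$ be open and normal, and write $1$ as the sum of the characteristic functions of the fibers of $\G/G\to\G/WG$. A nontrivial orbit of the pro-$p$ group $P_x$ on $\G/WG$ contributes zero to $\mu(1)$. Hence $P_x$ has a fixed point in each $\G/WG$, and by compactness it has one in $\G/G$. \qed

\begin{Remark}\label{rem-connective}
The identity \eqref{eq-frob} is available because the automorphism group of a formal group of finite height is pro-\'etale. For connective spectra one must also deal with the additive formal group, whose automorphisms have infinitesimal subgroups. For these the trace does not commute with Frobenius. This is why the argument does not apply to connective $tmf$.
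\end{Remark}

\section{Thom spectra and orientations}\label{s-thom}

\subsection{A Thom class bounds the inertia}

\begin{Proposition}\label{p-finite}
Let $X$ be an even ring which orients a bundle $\xi$ as in \eqref{eq-xi}, with $\deg\xi\neq0$. Then each wild inertia group of $X$ is finite, of order dividing $\deg\xi$. Consequently there is a unital map $EO\to X$.
\end{Proposition}

\begin{proof}
Choose a complex orientation $t\in E^2(\CP)$ and a unit $u\in\pi_2E$, and put $y=ut$. Then $(E\otimes X)^0(\CP)=A[[y]]$. For $g\in\G$ write $g(t)=\lambda_g(y)\,t$. The Thom class $\tau\in E^0(M\xi)$ determined by $t$ satisfies
\[
 g(\tau)=\tau\prod_a\lambda_g([a](y))^{c_a}.
\]
The image in $(E\otimes X)^0(M\xi)$ of an $X$-orientation is fixed by $\G$, and it has the form $w\tau$ with $w\in A[[y]]^\times$. Thus
\begin{equation}\label{eq-cocycle}
 g(w)\prod_a\lambda_g([a](y))^{c_a}=w.
\end{equation}

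Let $x\colon\Ab\to\Omega$ be a point. The group $P_x$ acts faithfully on $\Omega((y))$ by continuous $\Omega$-algebra automorphisms, through its action on $\Gamma$, and the map $A[[y]]\to\Omega[[y]]$ induced by $x$ is equivariant. For $g\in P_x$ we have $g(u)\equiv u$ modulo $\m$, so the image of $\lambda_g([a](y))$ is $g([a]_\Gamma(y))/[a]_\Gamma(y)$. Hence \eqref{eq-cocycle} says that $P_x$ fixes
\[
 f=x(w)\prod_a\bigl([a]_\Gamma(y)\bigr)^{c_a}\in\Omega((y)).
\]
The series $[a]_\Gamma(y)$ has valuation $p^{nv_p(a)}$, so $f$ has valuation $\deg\xi$. Inverting $f$ if necessary, we may suppose that its valuation is positive. Then $\Omega((y))$ is an extension of $\Omega((f))$ of degree $|\deg\xi|$, and $P_x$ is a group of automorphisms of this extension. So its order divides the degree.

The last statement follows from Lemma \ref{l-max} and Theorem \ref{t-inertia}.
\end{proof}

\begin{Remark}
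One can often do better than $EO$. The bundle $L+L^{-1}-2$ has degree $2$, so at every height $E^{h\{\pm1\}}$ maps unitally to $MSp$ and to $MSU$. At $p=2$ the bundle $(L-1)^3$ has degree $4-3\cdot2^n$. So the wild inertia groups of $MU\langle6\rangle$ have order at most $2$ at height $1$, at most $8$ at height $2$, and at most $4$ at all greater heights.
\end{Remark}

\subsection{Multiplicative orientations}

Every $\xi$ as in \eqref{eq-xi} extends along $L-1\colon\CP\to BU$ to a double loop map $BU\to BU$; compare \cite{CM}. Indeed, under $BU\simeq\Omega^2BSU$ the class $L-1$ is adjoint to a map $\beta\colon\Sigma^2\CP\to BSU$, and $\beta^*c_{j+1}$ generates $H^{2j+2}(\Sigma^2\CP;\Z)$. So the relative cohomology of $\beta$ is even. Since $\pi_*BSU$ is free and even, the adjoint of $\xi$ extends along $\beta$, and we loop the extension twice.

Fix such a double loop map, taking multiplication by $m$ when $\xi=m(L-1)$, and let $T_\xi$ be its Thom spectrum. It is an $E_2$ ring with an $E_2$ map to $MU$ \cite[Chapter IX]{LMS}. In particular it is an even ring which orients $\xi$. We define $T_{q\xi}$ using $q$ times the chosen map, so that the Thom diagonal $T_{q\xi}\to T_\xi^{\otimes q}$ is a ring map.

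\begin{Lemma}\label{l-quillen}
If $R$ is a complex orientable ring, then restriction to $\CP$ is a bijection from ring maps $T_\xi\to R$ to $R$-orientations of $\xi$.
\end{Lemma}

\begin{proof}
A complex orientation gives one ring map $T_\xi\to MU\to R$. Dividing by this Thom class identifies the ring maps with the maps of graded $R_*$-algebras
\[
 R_*BU=R_*[b_1,b_2,\dots]\to R_*,
\]
and identifies the orientations with $1+\tilde R^0(\CP)$. The $b_i$ form a basis of $\tilde R_*\CP$.
\end{proof}

\begin{Lemma}\label{l-descend}
Let $(Y,\Pi)$ be as in \eqref{eq-pairs}, and let $\phi\colon T_\xi\to Y$ be a ring map whose homotopy class is fixed by $\Pi$. Then there is a ring map $T_{q\xi}\to Y^{h\Pi}$ for some power $q$ of $p$.
\end{Lemma}

\begin{proof}
By Lemma \ref{l-power}(1), some power $\phi^{q_1}\colon T_{q_1\xi}\to Y$ lifts to a map $\tau\colon T_{q_1\xi}\to Y^{h\Pi}$. The restriction of $\tau$ to a fiber is $1+\epsilon_0$, where $\epsilon_0$ vanishes in $Y$. By Lemma \ref{l-power}(2) this is a unit, so $\tau$ induces a Thom isomorphism.

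Let $\mu$ be the product of $T_{q_1\xi}$. Over $BU\times BU$ we may write
\[
 \tau\circ\mu=(1+\epsilon_1)(\tau\times\tau).
\]
The class $\epsilon_1$ vanishes in $Y^0(BU\times BU)$, because $\phi^{q_1}$ is a ring map. By Lemma \ref{l-power}(2), there is a power $q_2$ of $p$ with $(1+\epsilon_0)^{q_2}=1$ and $(1+\epsilon_1)^{q_2}=1$. Then $\tau^{q_2}$ is a ring map $T_{q_1q_2\xi}\to Y^{h\Pi}$.
\end{proof}

\begin{Corollary}\label{c-exists}
For every finite subgroup $G\subset\G$ there is a ring map $MU[m]\to E^{hG}$ for some $m\geq1$.
\end{Corollary}

\begin{proof}
Choose a ring map $\phi\colon MU\to E$. The product of the Thom classes $g\phi$, for $g\in G$, is a ring map $MU[\,|G|\,]\to E$ which is fixed by $G$. Apply Lemma \ref{l-descend}.
\end{proof}

\subsection{Removing the evenness hypothesis}

Write $d^0,d^1\colon E\to E\otimes E$ for the two unit maps. The next lemma says that, in order to descend a unital map out of $E$, it is enough to check the first cocycle condition.

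\begin{Lemma}\label{l-first}
Let $Y$ be a ring, and let $\phi\colon E\to E\otimes Y$ be a unital map such that $(d^0\otimes Y)\phi\simeq(d^1\otimes Y)\phi$. Then there is a unital map $E\to Y$.
\end{Lemma}

\begin{proof}
Recall the fiber sequence $J\xrightarrow{\iota}\one\to E$, and let $Q$ be the cofiber of $\iota^{\otimes2}$. Then $Q$ is the pullback of $d^0$ and $d^1$, and the fiber of $Q\to E$ is $J\otimes E$. By hypothesis $\phi$ lifts to a map $\psi\colon E\to Q\otimes Y$.

The difference between $\psi(1)$ and the canonical element of $\pi_0(Q\otimes Y)$ comes from $\pi_0(J\otimes E\otimes Y)$. As $J\otimes E\otimes Y$ is an $E$-module, every map to it from $\one$ extends over $E$. After subtracting such an extension from $\psi$, we find that the canonical map $\one\to Q\otimes Y$ extends over $E$.

It follows that the composite $\theta\colon J\to\one\to Y$ is null in $Q\otimes Y$, and so factors through $\iota^{\otimes2}\otimes Y$. The map $\iota\otimes Y$ is $\theta\otimes Y$ followed by the product of $Y$, so it too factors through $\iota^{\otimes2}\otimes Y$. Tensoring with $\iota^{\otimes(j-1)}$ shows that $\iota^{\otimes j}\otimes Y$ factors through $\iota^{\otimes(j+1)}\otimes Y$ for all $j\geq1$. By \S\ref{s-recall}(c), the map $\iota\otimes Y$ is null. Hence $\theta$ is null, and the unit of $Y$ extends over $E$.
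\end{proof}

\begin{Proposition}\label{p-ringmap}
Let $X$ be any ring which orients a bundle $\xi$ of nonzero degree. Then there is a ring map $T_{q\xi}\to X$ for some power $q$ of $p$.
\end{Proposition}

\begin{proof}
Fix an $X$-orientation of $\xi$. Let $U\subset\G$ be a torsion-free open normal subgroup, and put $Y=E^{hU}\otimes X$. We first show that $Y$ is complex orientable.

The ring $E^{hU}\otimes T_\xi$ is even. Each of its inertia groups lies in an inertia group of $E^{hU}$, and hence in $U$. It also lies in an inertia group of $T_\xi$, which is finite by Proposition \ref{p-finite}. So it is trivial, and Theorem \ref{t-inertia} with $G=1$ gives a unital map $s\colon E\to E^{hU}\otimes T_\xi$.

By Lemma \ref{l-quillen}, the $X$-orientation determines a ring map $\phi\colon T_\xi\to E\otimes X$. The two resulting ring maps $T_\xi\to E\otimes E\otimes X$ restrict to the same orientation of $\xi$, so by the same lemma they are homotopic. Therefore the composite
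\[
 E\xrightarrow{\ s\ }E^{hU}\otimes T_\xi\xrightarrow{1\otimes\phi}E^{hU}\otimes E\otimes X\simeq E\otimes Y
\]
satisfies the hypothesis of Lemma \ref{l-first}. We obtain a unital map $E\to Y$, and so $Y$ is complex orientable.

Now Lemma \ref{l-quillen} gives a unique ring map $T_\xi\to Y$ extending the image of the $X$-orientation. By uniqueness it is fixed by $\Pi=\G/U$. Since $Y^{h\Pi}\simeq X$, Lemma \ref{l-descend} completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{t-universal} and Corollary \ref{c-rigid}}

Suppose that (1) holds. Proposition \ref{p-ringmap} gives a ring map $T_{q\xi}\to X$, and Proposition \ref{p-finite} gives a unital map $EO\to T_{q\xi}$. This proves (4).

If (4) holds, then Corollary \ref{c-exists} gives a unital map $MU[m]\to X$. Twice a real bundle underlies its complexification, so (2) holds with the multiple $2m$. If (2) holds, then some $m(L-1)$ is $X$-orientable, and Proposition \ref{p-ringmap} gives a ring map $MU[qm]\to X$, which is (3). Clearly (3) implies (1).

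If (4) holds, then the identity of $X$ factors as $X\to EO\otimes X\to X\otimes X\to X$, which gives (5). Conversely, if $X$ is a retract of an $EO$-module $N$, then $\one\to X\to N$ extends over $EO$, and composing with the retraction gives (4). This proves the theorem.

The first statement of the corollary follows by composing a Thom class with the map in (4). Let $n=2$. At $p=2$ and $3$ we may take $P_{\max}$ to be the subgroup $Q_8$, respectively $C_3$, of the automorphism group of the supersingular curve. Then $EO$ receives a ring map from $tmf$, and it orients string bundles by \cite{AHR}. At $p\geq5$ we have $EO=E$, which orients all oriented bundles. The converse follows from \eqref{eq-cover} with $r=4$. \qed

\section{Sections of orientations}\label{s-split}

\subsection{The even case}

\begin{Proposition}\label{p-section}
Let $X$ be an even, virtually orientable ring, let $G\subset\G$ be finite, and let $\sigma\colon X\to E^{hG}$ be a ring map. If the induced map
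\[
 \bar\sigma\colon\Ab\to C(\G/G,k)
\]
is surjective, then $\sigma$ has a section.
\end{Proposition}

\begin{proof}
Write $P=P_{\max}$. We first construct a section of $EO\otimes\sigma$. By Lemma \ref{l-basis}, there is a $P$-stable family $\mathcal W$ of open and closed subsets of $\G/G$ whose characteristic functions $1_W$ form a basis of $C(\G/G,k)$.

Choose one $W$ in each orbit, let $H\subset P$ be its stabilizer, and choose $b\in A$ mapping to $1_W$. The element $\prod_{h\in H}hb$ is fixed by $H$, so by Lemma \ref{l-power} some power of it lifts to a class
\[
 z_W\in\pi_0\bigl((E\otimes X)^{hH}\bigr).
\]
Since $1_W$ is idempotent and fixed by $H$, the class $z_W$ still maps to $1_W$.

By adjunction $z_W$ gives a $P$-equivariant map $(P/H)_+\otimes\one\to E\otimes X$. Extending $E$-linearly and summing over the orbits, we obtain a $P$-equivariant map of $E$-modules
\[
 \alpha\colon E\otimes\mathcal W_+\to E\otimes X.
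\]
The composite $(E\otimes\sigma)\alpha$ takes the generator indexed by each $W\in\mathcal W$ to $1_W$ modulo $\m$. On homotopy groups it is therefore a map of completed free modules which is an isomorphism modulo $\m$, and so it is an equivalence. Taking homotopy fixed points for $P$ shows that $EO\otimes\sigma$ has a section.

Now let $\partial\colon E^{hG}\to C$ be the map to the cofiber of $\sigma$. We have shown that $EO\otimes\partial$ is null. Hence so is the composite
\begin{equation}\label{eq-boundary}
 E^{hG}\xrightarrow{\ \partial\ }C\to EO\otimes C.
\end{equation}
The actions of $X$ on itself and on $E^{hG}$ are compatible with $\sigma$, so they extend to a map of cofiber sequences, with third component $X\otimes C\to C$. Precomposing with the unit of $X$ gives an endomorphism of the cofiber sequence of $\sigma$ which is the identity on two terms, and hence an equivalence on $C$. Thus $C\to X\otimes C$ has a left inverse.

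By Proposition \ref{p-finite}, the map $C\to X\otimes C$ factors through $EO\otimes C$. So the second map of \eqref{eq-boundary} has a left inverse, and $\partial$ is null.
\end{proof}

\begin{Lemma}\label{l-onto}
Let $X$ be an even, virtually orientable ring, and let $\sigma\colon X\to E^{hG}$ be a ring map. If $G$ is a maximal finite subgroup, then $\bar\sigma$ is surjective.
\end{Lemma}

\begin{proof}
Let $x\colon\Ab\to k$ be the composite of $\bar\sigma$ with evaluation at the identity coset. By equivariance, the composite of $\bar\sigma$ with evaluation at $gG$ is $gxg^{-1}$. The group
\[
 H=\{g\in\G\mid gxg^{-1}=x\}
\]
contains $G$, and $H\cap\SS=I_x$ is finite by Proposition \ref{p-finite}. So $H$ is finite, and $H=G$ by maximality. This says that the image of $\bar\sigma$ separates the points of $\G/G$.

The image is a $k$-subalgebra. Along with $f$ it contains $1-(f-c)^{|k|-1}$, the characteristic function of $f^{-1}(c)$. The subsets whose characteristic functions lie in the image therefore form a Boolean algebra which separates points. By compactness it contains every open and closed subset.
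\end{proof}

\subsection{Proof of Theorem \ref{t-split} and Corollary \ref{c-summand}}

Let $X$ be virtually orientable. By Theorem \ref{t-universal} there is a ring map $\phi\colon MU[m]\to X$. The ring $MU[m]$ is even and virtually orientable, so by Lemma \ref{l-onto} and Proposition \ref{p-section} the map $\sigma\phi$ has a section $s_0$. Then $s=\phi s_0$ is a section of $\sigma$. This proves (1).

If $G$ contains $P_{\max}$, then Theorem \ref{t-universal} also gives a unital map $v\colon E^{hG}\to EO\to X$, and
\[
 v+s\circ(1-\sigma v)
\]
is a unital section of $\sigma$. Conversely, the composite of a unital section with the map of Corollary \ref{c-exists} is a unital map $MU[m]\to X$, so $X$ is virtually orientable. This proves (2).

Corollary \ref{c-summand} follows by applying (1) to the map of Corollary \ref{c-exists}. \qed

\appendix

\section{Finite subgroups of the stabilizer group}\label{s-groups}

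\subsection{Maximal $p$-subgroups}

A finite abelian subgroup of $D^\times$ lies in a subfield, and so it is cyclic. A nontrivial finite $p$-subgroup $P\subset\SS$ has a central subgroup $C$ of order $p$, and it follows that $C$ is its only subgroup of order $p$. The following fact is well known.

\begin{Lemma}\label{l-max}
There is a finite $p$-subgroup $P_{\max}\subset\SS$ such that every finite $p$-subgroup of $\SS$ is conjugate in $\G$ to a subgroup of $P_{\max}$.
\end{Lemma}

\begin{proof}
For $j\geq1$, the group $\SS$ contains a cyclic group of order $p^j$ if and only if $(p-1)p^{j-1}$ divides $n$. The only noncyclic finite $p$-group which occurs is $Q_8$, and it occurs exactly when $p=2$ and $n\equiv2\pmod4$ \cite{Hewett}. In that case the cyclic $2$-subgroups have order at most $4$. So in all cases there is a finite $p$-subgroup in which the others embed abstractly.

Each of these groups generates a simple subalgebra of $D$, namely $\Q_p(\zeta_{p^j})$ or the Hamilton quaternions over $\Q_2$, and an isomorphism between two such groups extends to the algebras. By the Skolem--Noether theorem it is conjugation by an element of $D^\times$. Finally, $D^\times$ is generated by $\SS$ and the Frobenius endomorphism of $\Gamma$, and conjugation by the latter is the action of a generator of $\Gal(k/\F_p)$.
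\end{proof}

\subsection{The adjoint representation}

\begin{Lemma}\label{l-perm}
Let $P\subset\SS$ be a finite $p$-group. Then $D$ has a $\Q_p$-basis which is permuted by the conjugation action of $P$.
\end{Lemma}

\begin{proof}
We may suppose that $P\neq1$, so that $e=n/(p-1)$ is an integer. Since $D\otimes\bar\Q_p$ is a matrix algebra, the character of the conjugation action is
\[
 \chi(g)=\Trd(g)\Trd(g^{-1}),
\]
where $\Trd$ is the reduced trace. On a subfield $F\subset D$, the reduced trace is $n/[F:\Q_p]$ times the field trace. If $g$ has order $p^j$, then $\Q_p(g)\cong\Q_p(\zeta_{p^j})$. The trace of $\zeta_{p^j}$ is $-1$ for $j=1$ and $0$ for $j\geq2$. Thus $\chi(1)=n^2$, the value of $\chi$ on $C\setminus\{1\}$ is $e^2$, and $\chi$ vanishes outside $C$.

Write $\rho_{P/C}$ and $\rho_P$ for the permutation characters of $P/C$ and $P$. Comparing values, we have
\[
 \chi=a\,\rho_{P/C}+(p-2)\,a\,\rho_P,\qquad a=\frac{p\,e^2}{|P|}.
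\]
The multiplicity of the trivial character is $(p-1)a$, so this is an integer. As $a\in\Z[1/p]$, it follows that $a$ is an integer. Hence $\chi$ is the character of a permutation representation, and representations over $\Q_p$ are determined by their characters.
\end{proof}

\begin{Proposition}\label{p-tower}
Let $P\subset\SS$ be a finite $p$-group. There are open subgroups $V_0\supset V_1\supset\cdots$ of $\SS$, with intersection $P$, such that every finite subgroup of $V_i$ is conjugate into $P$ by an element of $V_i$.
\end{Proposition}

\begin{proof}
Let $\Lambda$ be the $\Z_p$-span of a basis as in Lemma \ref{l-perm}. After multiplying by a power of $p$, we may suppose that the lattices $\Lambda_i=p^i\Lambda$ satisfy
\begin{equation}\label{eq-lattice}
 \Lambda_i\subset p^2\mathcal O,\qquad \Lambda_i\cdot\Lambda_i\subset p\,|P|\,\Lambda_i
\end{equation}
for all $i\geq0$. Then $U_i=1+\Lambda_i$ is a torsion-free open subgroup of $\SS$ which is normalized by $P$. Put $V_i=U_i\rtimes P$. These groups have intersection $P$.

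A finite subgroup of $V_i$ projects isomorphically onto a subgroup $H\subset P$. So it has the form $\{c_hh\mid h\in H\}$, where $c_h\in U_i$ and $c_{gh}=c_g\,{}^gc_h$. Here ${}^gc$ denotes $gcg^{-1}$. Let
\[
 u=\frac1{|H|}\sum_{h\in H}c_h=1+\alpha,\qquad \alpha\in|P|^{-1}\Lambda_i.
\]
Then $c_g\,{}^gu=u$ for all $g\in H$, and so by \eqref{eq-lattice}
\[
 \alpha-{}^g\alpha=(c_g-1)\,{}^gu\in\Lambda_i.
\]
Since $\Lambda_i$ has a basis permuted by $H$, every $H$-invariant element of $D/\Lambda_i$ lifts to $D^H$. Thus $\alpha=\beta+\ell$ with $\beta\in D^H$ and $\ell\in\Lambda_i$.

We have $\beta\in|P|^{-1}\Lambda_i$, so $\Lambda_i\beta\subset p\Lambda_i$, and therefore $\Lambda_i(1+\beta)=\Lambda_i$. It follows that
\[
 v=u(1+\beta)^{-1}=1+\ell(1+\beta)^{-1}
\]
lies in $U_i$. As $\beta$ is fixed by $H$, we still have $c_g\,{}^gv=v$. That is, $c_gg=vgv^{-1}$ for all $g\in H$.
\end{proof}

\subsection{Functions on a profinite set}

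\begin{Lemma}\label{l-basis}
Let a finite group $P$ act on a metrizable profinite space $Z$. There is a $P$-stable family of open and closed subsets of $Z$ whose characteristic functions form a basis of $C(Z,k)$.
\end{Lemma}

\begin{proof}
Consider finite $P$-stable partitions of $Z$ into open and closed sets. Call one \emph{pointed} if each part $W$ contains a point fixed by the stabilizer of $W$. We claim that every open cover is refined by a pointed partition, and we argue by induction on the largest order of a point stabilizer.

Let $Z'$ be the closed set where this order is attained. For $z\in Z'$, with stabilizer $H_z$, choose an $H_z$-stable open and closed neighborhood $W_z$. We take it so small that it is disjoint from $gW_z$ for $g\notin H_z$, and that each of its translates lies in a member of the cover. Finitely many of the sets $PW_{z_1},\dots,PW_{z_r}$ cover $Z'$. Put
\[
 W_j=W_{z_j}\setminus\bigcup_{l<j}PW_{z_l},
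\]
and discard those $W_j$ which miss $Z'$. The stabilizer of a remaining $W_j$ is $H_{z_j}$. The stabilizer of a point of $W_j\cap Z'$ is contained in $H_{z_j}$ and has the same order, so the two are equal. The translates of the remaining $W_j$ thus form a pointed partition of an open and closed neighborhood of $Z'$. The inductive hypothesis applies to its complement, and the claim follows.

Choose pointed partitions $\mathcal P_1,\mathcal P_2,\dots$, each refining the one before, with diameters tending to zero. Each $W\in\mathcal P_i$ contains a part $W'\in\mathcal P_{i+1}$ with the same stabilizer, namely one containing a fixed point of that stabilizer. So we may choose an assignment $W\mapsto W'\subset W$ which is equivariant. The required family is
\[
 \mathcal P_1\ \cup\ \bigcup_{i\geq1}\bigl(\mathcal P_{i+1}\setminus\{W'\mid W\in\mathcal P_i\}\bigr).
\]
Indeed, by induction its members from the first $i$ stages give a basis for the functions which are constant on the parts of $\mathcal P_i$.
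\end{proof}

\end{document}
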